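\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Av}{Av}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\title{The Poisson--Dirichlet law for loops\\ in the double-dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent uniform dimer covers of the torus $\Z^d/L\Z^d$, drawn together, form a family of disjoint loops. For $d>2$ the loop through a given vertex is known to have expected length of order $L^d$. Our first result identifies the limiting law of the loop lengths. For every $d>2$ the ordered lengths, divided by $L^d$, converge in distribution to $\m$ times a Poisson--Dirichlet sequence with parameter one. Here $\m>0$ is a deterministic constant, which tends to one as $d\to\infty$. In particular, two typical vertices lie on the same loop with probability tending to $\m^2/2$. Our second result concerns a single dimer cover. We show that its law has an infinite-volume limit, and that the correlation of any number of distant groups of monomers factorises.
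\end{abstract}

\section{Introduction}
A dimer cover of a graph is a set of edges touching every vertex exactly once. Planar dimer covers can be analysed through determinants, but in $\Z^d$, $d>2$, this tool is missing and much less is known. This paper is about the double-dimer model, the loop soup obtained by overlaying two independent uniform covers. Loop soups in three or more dimensions are conjectured to share a universal feature: their macroscopic loops should fill a deterministic fraction of the volume, and should divide it according to a Poisson--Dirichlet law \cite{GUW,GLU,Nahum,U}. Such laws have been proved on the complete graph \cite{Schramm,BKLM}, for annealed spatial permutations \cite{BetzU,EP}, and for directed permutations on asymmetric tori \cite{HH}. For a loop model related to the XY model, Benassi and Ueltschi \cite{BenassiU} verified one consequence of the conjecture, the formula for the probability that distant sites form an even partition.

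Our first result proves the conjecture for the double-dimer model in every dimension $d>2$. Taggi \cite{T} showed that the correlation between two monomers stays positive in these dimensions. From this, Quitmann and Taggi \cite{QT} deduced that the loop through the origin of a torus of side $L$ has expected length at least $cL^d$, and that it visits distant points of the axes with probability at least $c$. Klippel, Taggi and Wu \cite{KTW} recently extended these lower bounds to more general edge weights. We show that \textbf{(1)} the whole sequence of loop lengths, divided by $L^d$, converges to a constant multiple of the Poisson--Dirichlet law with parameter one, and \textbf{(2)} the connection probability has an explicit limit, valid at all but boundedly many vertices of the torus.

Our second result, on which the first rests, concerns one dimer cover. We prove that the uniform measure on the torus converges as $L\to\infty$. We also prove that monomer correlations of every order behave like those of a planar spin whose length is deterministic and whose direction is uniform. A law of this type for the magnetisation of the quantum Heisenberg ferromagnet at low temperature was recently obtained in \cite{OAI}, by other methods and without determining the loop lengths.

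The proofs combine reflection positivity \cite{FSS,FILS,SS,T} with the switching of alternating paths \cite{HL,KRS}. The exchange of two configurations along infinite paths, and the use of Hall's theorem to patch dimer covers, are borrowed from Chandgotia, Sheffield and Wolfram \cite{CSW}, the former going back to \cite{Sheffield}. The two main new steps are a counting argument, which shows that infinite paths are indistinguishable in a sense close to that of Lyons and Schramm \cite{LS}, and a second moment computation for the number of contacts between long arcs.

\section{Definitions and results}
Let $L\geq4$ be even, let $\T_L=(V_L,E_L)$ be the nearest-neighbour graph on $\Z^d/L\Z^d$, and put $N=L^d$. Limits in $L$ are taken along even integers. The origin is $o$, and $V_L^e$, $V_L^o$ are the sets of even and odd vertices. For $A\subset V_L$, let $\D(A)$ be the set of dimer covers of the graph obtained by removing $A$. We write
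\[
Z(A)=|\D(A)|,\qquad Z=Z(\emptyset),\qquad G(A)=Z(A)/Z .
\]
When $Z$ or $G$ has several arguments, which may be vertices, sets or paths, it is evaluated at their union if they are vertex-disjoint and is zero otherwise. The symbol $\Av$ denotes a uniform average, and
\[
\gamma_L=\Av_{x\in V_L^o}G(o,x).
\]

\paragraph{The double-dimer model.}
Let $P_L$ be the uniform measure on pairs $(M,M')\in\D(\emptyset)^2$, with expectation $\mathbb E_L$. The components of $M\cup M'$ are called loops; a doubled edge is a loop of length two. Let $\ell_1\geq\ell_2\geq\dots$ be their numbers of vertices, followed by zeros. We write $L_o$ for the loop through $o$, and $x\leftrightarrow y$ if $x$ and $y$ are in the same component.

The Poisson--Dirichlet law $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of the sequence $U_1$, $(1-U_1)U_2$, $(1-U_1)(1-U_2)U_3,\dots$, where the $U_i$ are independent and uniform on $[0,1]$. Let $r_d$ be the expected number of returns of simple random walk on $\Z^d$ to its starting point.

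\begin{theorem}\label{thm:1}
Suppose that $d>2$. The limit $\gamma=\lim_L\gamma_L$ exists and is positive. With $\m=2d\gamma$,
\begin{equation}\label{eq:PD}
\Big(\frac{\ell_1}{N},\frac{\ell_2}{N},\dots\Big)\ \Longrightarrow\ \m\,(Y_1,Y_2,\dots),\qquad (Y_i)\sim\mathrm{PD}(1),
\end{equation}
in the product topology. Moreover, for every $\varepsilon>0$,
\begin{equation}\label{eq:two}
\lim_{L\to\infty}\frac{\mathbb E_L|L_o|}{N}=\frac{\m^2}{2},\qquad
\sup_L\ \#\Big\{x\in V_L:\ \Big|P_L(o\leftrightarrow x)-\frac{\m^2}{2}\Big|>\varepsilon\Big\}<\infty .
\end{equation}
Finally,
\begin{equation}\label{eq:m}
1-2r_d-\frac1{\sqrt{2d}}\ \leq\ \m\ \leq\ 1-\frac1{2d}.
\end{equation}
\end{theorem}

Since $r_d\to0$, the first limit in \eqref{eq:two} tends to $1/2$ as $d\to\infty$. The lower bound for this quantity in \cite[Theorem 2.1]{QT} is of order $d^{-2}$. The same theorem states the upper bound $\frac1{2d}(2-\frac1{2d})$, which therefore fails for large $d$. Its proof equates $P_L(o\leftrightarrow \boldsymbol e_1)$ with the probability that the edge $\{o,\boldsymbol e_1\}$ is occupied, although a loop can visit both vertices without using that edge. Theorem \ref{thm:1} describes the macroscopic loops; it does not say whether the remaining volume is taken up by loops of bounded length.

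\paragraph{Monomer correlations.}
The charge $q(S)$ of a finite set $S\subset\Z^d$ is its number of even vertices minus its number of odd vertices. For large $L$ we regard $S$ as a subset of $V_L$. The letters $t,t_1,t_2,\dots$ always denote even vertices, and averages over them are taken over $V_L^e$.

\begin{theorem}\label{thm:2}
Suppose that $d>2$. The uniform measure on $\D(\emptyset)$ converges locally as $L\to\infty$, and $\gamma_L$ converges to a limit $\gamma>0$. There is a function $g\geq0$ on the finite subsets of $\Z^d$, invariant under all symmetries of the lattice and with $g(\{o\})=\sqrt\gamma$, such that for all finite $S_1,\dots,S_n$,
\begin{equation}\label{eq:fact}
\lim_{L\to\infty}\ \Av_{t_1,\dots,t_n}\Big|G(S_1+t_1,\dots,S_n+t_n)-\one\Big\{\sum_iq(S_i)=0\Big\}\prod_i g(S_i)\Big|=0 .
\end{equation}
\end{theorem}

For example, the correlation of $k$ even and $k$ odd monomers at typical positions tends to $\gamma^k$. The results of \cite{T,KTW} bound this quantity from below when $k=1$.

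\section{Proof of the theorems}
Theorem \ref{thm:1} is derived from Theorem \ref{thm:2} by making the split--merge heuristics of \cite{GLU} rigorous. Rotating two parallel dimers on a plaquette splits a loop or merges two loops, and it preserves the measure. This forces the Poisson--Dirichlet law, provided that the number of plaquettes on which two long arcs meet is proportional to the product of their lengths. We prove the proportionality by giving the arcs random signs and computing a second moment, which is a combination of monomer correlations.

For Theorem \ref{thm:2} the main task is to exclude the coexistence of several phases. We overlay covers from two putative phases and exchange them along infinite paths. If this changed the local statistics, there would be paths with different ergodic averages. Joining two of them would give a path with a recognisable junction, and a counting argument shows that such junctions are too rare. Hall's theorem then expresses monomer correlations through local statistics.

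We start from the following result.

\begin{theorem}[{\cite[Theorem 2.1]{T}}]\label{thm:T}
If $d>2$, then $\liminf_L\gamma_L>0$.
\end{theorem}

The reference is to the revised arXiv version of \cite{T}, which corrects a constant in the published version and gives a separate argument for $d=3$. Only positivity is used here. For $d\geq4$ it also follows from the proof of \eqref{eq:m} below, which is the argument of \cite{SS}.

For $h\geq0$, let $Z_h(A)$ be the total weight of all matchings of $\T_L$ with $A$ removed, where each uncovered vertex outside $A$ has weight $h$. Put $G_h(A)=Z_h(A)/Z_h(\emptyset)$, so that $G_0=G$. Let $\mu_{L,h}$ be the corresponding probability measure for $A=\emptyset$. Throughout, $\alpha=(d-2)/(2d)$ and $B_r=[-r,r]^d\cap\Z^d$. The next lemma is a form of Gaussian domination, and is proved in the appendix. What matters is that (b) is uniform in $A$.

\begin{lemma}\label{lem:RP}
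The following hold for all $L$, all $h\geq0$ and all $A\subset V_L$.
\begin{itemize}
\item[(a)] $G_h(A)\leq1$.
\item[(b)] If $V'$ is $V_L^e$ or $V_L^o$ and $\emptyset\neq Y\subset V'$, then
$\Av_{y\in Y}\big|G_h(A,y)-\Av_{z\in V'}G_h(A,z)\big|\leq C|Y|^{-\alpha}$, where $C$ depends only on $d$.
\item[(c)] For non-zero $k$ in the dual torus, $\hat G(k):=\sum_xG(o,x)e^{ik\cdot x}\leq\frac1{2d(1-J(k))}$, where $J(k)=\frac1d\sum_j\cos k_j$.
\end{itemize}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:1}}
In this subsection we assume Theorem \ref{thm:2}.

\paragraph{Random signs.}
For $U\subset V_L$, let $Q_U$ give mass $Z^{-2}$ to each pair $(M,M')$ in $\bigcup_{A\subset U}\D(A)\times\D(U\setminus A)$. Then $Q_\emptyset=P_L$, and $Q_U$ has total mass at most $2^{|U|}$. A \emph{curve} is a component of the edge set $M\triangle M'$. It is either a loop of length at least four or a path with both ends in $U$. Exchanging $M$ and $M'$ on a curve preserves $Q_U$. We direct the dimers of $M$ from even to odd and those of $M'$ from odd to even, so that every curve is directed.

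Give the curves independent uniform signs. Let $s(e)$ be the sign of the curve containing the edge $e$, with $s(e)=0$ if there is none. Put also $\tilde s(e)=\one_M(e)-\one_{M'}(e)$.

Let $\phi_x,\phi'_x$ be commuting variables with square zero, and write $\phi_A=\prod_{x\in A}\phi_x$. Define a linear functional by $\langle\phi_A\phi'_B\rangle=G(A)G(B)$. For an edge $e=\{x,a\}$ with $x$ even, put
\[
\Sigma_e=i(\phi_x\phi'_a-\phi'_x\phi_a),\qquad
\tilde\Sigma_e=\phi_x\phi_a-\phi'_x\phi'_a,\qquad\text{and let}\quad
\Pi_U=\prod_{u\in U}(\phi_u+\phi'_u).
\]

\begin{lemma}\label{lem:signs}
If the edges $f_1,\dots,f_n$ are vertex-disjoint from each other and from $U$, then
\[
Q_U\Big[\prod_ls(f_l)\Big]=\Big\langle\Pi_U\prod_l\Sigma_{f_l}\Big\rangle,\qquad
Q_U\Big[\prod_l\tilde s(f_l)\Big]=\Big\langle\Pi_U\prod_l\tilde\Sigma_{f_l}\Big\rangle .
\]
\end{lemma}
\begin{proof}
The second identity follows from the definitions. The right side of the first is a weighted count of pairs of matchings. Overlay such a pair, add the edges $f_l$, and forget the colours. The result is a multigraph which contains the $f_l$ and has degree one on $U$ and two elsewhere. The left side is a sum over the same multigraphs. For a fixed multigraph both sides factor over components, and components containing no $f_l$ contribute equally.

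Consider a component containing $j\geq1$ of the $f_l$. On the left it contributes $2$ if $j$ is even and $0$ if $j$ is odd; this includes a doubled edge, for which $j=1$. On the right, removing the $f_l$ leaves paths, and a colouring of each path is a choice of its direction. The term $i\phi_x\phi'_a$ requires both adjacent paths to point towards $f_l$, and $-i\phi'_x\phi_a$ requires both to point away. These two types must therefore alternate along the component. If $j$ is even, there are two choices, each of weight one. If $j$ is odd, a loop admits no choice and a path admits two, with weights $i$ and $-i$.
\end{proof}

For a polynomial $O$ in finitely many variables, define its symbol $\hat O(\theta,\theta')$ by the linear substitution
\[
\phi_A\phi'_B\ \mapsto\ g(A)g(B)\,e^{iq(A)\theta+iq(B)\theta'}.
\]
Write $O^t$ for the translate of $O$ by $t$. Since $G\leq1$, equation \eqref{eq:fact} gives
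\begin{equation}\label{eq:symbol}
\Av_{t_1,\dots,t_n}\big\langle O_1^{t_1}\cdots O_n^{t_n}\big\rangle\ \longrightarrow\ \frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\hat O_1\cdots\hat O_n\,d\theta\,d\theta' .
\end{equation}

\paragraph{Contacts between curves.}
Let $\mathcal P$ be the set of ordered pairs of opposite edges of a plaquette. Let $g_2$ be the value of $g$ on two opposite corners of a plaquette, and put $\kappa=g_2^2/\gamma^2$.

\begin{lemma}\label{lem:kappa}
We have $\kappa>0$.
\end{lemma}
\begin{proof}
Take distinct even vertices $x,x',x''$ and distinct odd vertices $a,b,c$. In a pair from $\D(\{x,x'',a,b\})\times\D(\{x',c\})$, the path starting at $x$ ends at $x'$, $a$ or $b$, by parity. Exchanging the matchings along it gives
\[
G(x,x'',a,b)G(x',c)\leq G(x',x'',a,b)G(x,c)+G(x'',b)G(x,x',a,c)+G(x'',a)G(x,x',b,c).
\]
Averaging over $a,b,c$ and using \eqref{eq:fact}, we get $g(\{x,x''\})\leq g(\{x',x''\})+2g(\{x,x'\})$. Diagonal steps connect the even sublattice. So if $g_2=0$, induction shows that $g$ vanishes on all pairs of even vertices. But by Lemma \ref{lem:RP}(b) and \eqref{eq:fact}, the average of $\gamma\,g(\{o,x\})$ over even $x\in B_R\setminus\{o\}$ is $\gamma^2+O(R^{-d\alpha})$.
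\end{proof}

For curves $I,I'$, let $n_I$ be the fraction of the edges of $\T_L$ that lie in $I$. Let $n^\pm_{II'}$ be the fraction of pairs $(e,e')\in\mathcal P$ with $e\in I$, $e'\in I'$ and $\tilde s(e)\tilde s(e')=\pm1$.

\begin{lemma}\label{lem:contacts}
Let $U$ be the set of endpoints of a fixed number of independent uniform edges, and let $\bar Q$ be the average of $Q_U$ over these edges. Then
\[
\bar Q\Big[\sum_{I\neq I'}\Big(n^+_{II'}-\frac\kappa2\,n_In_{I'}\Big)^2\Big]\longrightarrow0 .
\]
\end{lemma}
\begin{proof}
Put $\vartheta=\theta-\theta'$. The function $g$ equals $1/(2d)$ on an edge. For $(e,e')\in\mathcal P$ we therefore have
\[
\hat\Sigma_e=-2\gamma\sin\vartheta,\qquad
\widehat{\Sigma_e\Sigma_{e'}}=\frac2{(2d)^2}-2g_2^2\cos2\vartheta=c_0+\kappa\,\hat\Sigma_e^{\,2},
\]
with a constant $c_0$. The symbol of $\tilde\Sigma_e\tilde\Sigma_{e'}$ is a constant $\tilde c_0$. Define
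\[
X=\Av_{(e,e')\in\mathcal P}s(e)s(e')-\kappa\Big(\Av_{e\in E_L}s(e)\Big)^2-c_0,\qquad
\tilde X=\Av_{(e,e')\in\mathcal P}\tilde s(e)\tilde s(e')-\tilde c_0 .
\]
Expand $X^2$ and $\tilde X^2$. Terms in which edges overlap each other or $U$ contribute $O(1/N)$. To the other terms we apply Lemma \ref{lem:signs} and \eqref{eq:symbol}. In the limiting integrals the symbols of $X$ and $\tilde X$ vanish identically, so $\bar Q[X^2]\to0$ and $\bar Q[\tilde X^2]\to0$.

Given the matchings, $X+c_0$ is a quadratic form in the independent signs, with symmetric coefficients $n^+_{II'}+n^-_{II'}-\kappa n_In_{I'}$. Its variance is twice the sum of the squares of the off-diagonal coefficients. This sum therefore tends to zero in $L^1(\bar Q)$. Next, exchange $M$ and $M'$ on each curve independently with probability $1/2$. This preserves $\bar Q$ and turns $\tilde X+\tilde c_0$ into a quadratic form in independent signs with coefficients $n^+_{II'}-n^-_{II'}$. The same conclusion holds for these coefficients. Adding the two families of coefficients proves the lemma.
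\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Sample $(M,M')$ from $P_L$ and mark $k$ independent uniform edges $e_1,\dots,e_k$. If the marks are distinct and all lie on curves, they induce a permutation $\sigma$ of $\{1,\dots,k\}$, where $e_{\sigma(j)}$ is the first mark after $e_j$ along its directed loop. Let $p_L(\sigma)$ be the probability of obtaining $\sigma$. It is invariant under conjugation. Define $p'_L(\sigma)$ in the same way, except that $(e_1,e_2)$ is uniform in $\mathcal P$ and we also require $\tilde s(e_1)=\tilde s(e_2)$.

Suppose that $\sigma(1),\sigma(2)\notin\{1,2\}$. We claim that
\begin{equation}\label{eq:pp}
p'_L(\sigma)=\frac\kappa2\,p_L(\sigma)+o(1),\qquad p'_L(\sigma)=p'_L(\sigma\circ(1\,2))+o(1).
\end{equation}
In proving this we may ignore the event, of probability $O(1/N)$, that one of $e_3,\dots,e_k$ touches another mark.

For the first relation, fix $e_3,\dots,e_k$. To obtain $\sigma$, these marks must lie on curves and induce a prescribed permutation, and $e_1,e_2$ must lie on the arcs $I,I'$ which precede $e_{\sigma(1)}$ and $e_{\sigma(2)}$. Deleting the dimers $e_3,\dots,e_k$ is a mass-preserving injection into the support of $Q_U$, where $U$ is their set of endpoints. It turns $I$ and $I'$ into distinct curves. The conditional probabilities of the requirement on $e_1,e_2$ are $n_In_{I'}$ for $p_L$ and $n^+_{II'}$ for $p_L'$. Lemma \ref{lem:contacts} now gives the first relation.

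For the second, $e_1$ and $e_2$ belong to the same matching. Replace them by the other two sides of their plaquette, labelled so that each mark keeps its tail. The new marks are not doubled, since otherwise $\sigma(1)=2$ or $\sigma(2)=1$. This operation is a measure-preserving involution which exchanges the heads of $e_1$ and $e_2$. It changes $\sigma$ into $\sigma\circ(1\,2)$, which proves \eqref{eq:pp}.

By \eqref{eq:pp} and Lemma \ref{lem:kappa}, merging two cycles of a permutation without fixed points changes $p_L$ by $o(1)$. So all such permutations of $k$ elements have the same probability up to $o(1)$. Let $k$ be even, and let $\mathcal E_k$ be the set of permutations whose cycles all have even length. By Lemma \ref{lem:signs} and \eqref{eq:symbol},
\[
\sum_{\sigma\in\mathcal E_k}p_L(\sigma)=\Av_{e_1,\dots,e_k}\mathbb E_L\Big[\prod_js(e_j)\Big]+o(1)\longrightarrow\frac1{2\pi}\int_0^{2\pi}(2\gamma\sin\vartheta)^k\,d\vartheta=(2\gamma)^k\,\frac{((k-1)!!)^2}{k!}.
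\]
Since $|\mathcal E_k|=((k-1)!!)^2$, we conclude that
\begin{equation}\label{eq:plimit}
p_L(\sigma)\longrightarrow(2\gamma)^k/k!\qquad(\sigma\in\mathcal E_k).
\end{equation}

Put $\Psi_j(y)=\sum_iy_i^j$ and $y_i=\ell_i/(dN)$. Take positive even integers $j_1,\dots,j_n$ with sum $k$, and divide the marks into groups of these sizes. Up to $O(1/N)$, the moment $\mathbb E_L\prod_r\Psi_{j_r}(y)$ is the probability that each group lies on a single curve. This is the sum of $p_L(\sigma)$ over the $\sigma$ for which each group is contained in a cycle, and all these $\sigma$ belong to $\mathcal E_k$. The partition obtained by sampling $k$ points from $\mathrm{PD}(1)$ has the law of the cycle partition of a uniform permutation. So \eqref{eq:plimit} shows that the moment converges to $\mathbb E\prod_r\Psi_{j_r}(2\gamma Y)$. The functions $\Psi_2,\Psi_4,\dots$ are continuous and separate points on the compact set of non-negative decreasing sequences with sum at most two. The Stone--Weierstrass theorem gives \eqref{eq:PD}.

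The first part of \eqref{eq:two} follows because $\mathbb E_L|L_o|/N=\mathbb E_L\sum_i(\ell_i/N)^2$ and $\mathbb E\sum_iY_i^2=1/2$. For the second, take disjoint edges $e=\{y,a\}$ and $e'=\{y',a'\}$ with $y,y'$ even. Lemma \ref{lem:signs} gives the exact formula
\[
P_L(e\text{ and }e'\text{ lie on the same curve})=2\,G(y,a')\,G(y',a).
\]
If $x$ is at distance at least three from $o$, then $4P_L(o\leftrightarrow x)$ is the sum of this expression over $e\ni o$ and $e'\ni x$. By Lemma \ref{lem:RP}(b), for each $\delta>0$ the number of odd $z$ with $|G(o,z)-\gamma_L|>\delta$ is bounded uniformly in $L$. Hence $P_L(o\leftrightarrow x)=\frac12(2d\gamma_L)^2+O(\delta)$ outside a set of bounded size.

The upper bound in \eqref{eq:m} holds by Fatou's lemma, since a vertex lies on a doubled edge with probability $1/(2d)$. For the lower bound, write $1=\sum_{x\sim o}G(o,x)=\frac{2d}N\sum_kJ(k)\hat G(k)$. The summand is invariant under the shift by $(\pi,\dots,\pi)$, and the terms at $0$ and $(\pi,\dots,\pi)$ together contribute $2d\gamma_L$. Lemma \ref{lem:RP}(c) gives
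\[
1-2d\gamma_L\leq\frac2N\sum_{k\neq0}\frac{J_+(k)}{1-J(k)}\longrightarrow2\int\frac{J_+}{1-J}\leq2\int\frac{J}{1-J}+\int|J|\leq2r_d+\frac1{\sqrt{2d}},
\]
where the integrals are normalised averages over $[-\pi,\pi]^d$ and we used $\int J^2=1/(2d)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

\paragraph{Alternating paths.}
We begin with two estimates. In the second, $x\leftrightarrow z$ refers to the components of $M\cup M'$.

\begin{lemma}\label{lem:paths}
\begin{itemize}
\item[(a)] For $h\geq0$ and $A,U\subset V_L$ we have $\sum_\Gamma G_h(A,\Gamma)^2\leq1$, where $\Gamma$ ranges over the families of disjoint paths of odd length whose set of endpoints is $U$.
\item[(b)] For $h>0$ there is a function $\omega_h$ on $V_L$ such that, for all non-empty $Y\subset V_L$,
\begin{equation}\label{eq:omega}
\Av_{z\in Y}\omega_h(z)\leq C\big((hN)^{-1/2}+|Y|^{-\alpha/2}\big),
\end{equation}
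and such that the following holds for all $A$ and all $h'\geq0$. Weight the matchings $M$ of $\T_L$ with $A$ removed as in $G_{h'}(A)$, and let $M'\sim\mu_{L,h}$ be independent. Then the event $x\leftrightarrow z$ has weight at most $\omega_h(z-x)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take two matchings of the complement of $A\cup\Gamma$. Add the first, third, \dots\ edges of each path to one of them, and the remaining edges to the other. The family $\Gamma$ can be recovered as the union of the components meeting $U$. So the sum is at most $G_h(A)G_h(A,U)\leq1$.

(b) For $x,y$ of opposite parity, put $K(x,y)=\sum_\beta G_h(\beta)^2$, where $\beta$ ranges over the paths from $x$ to $y$. We use the identity of Heilmann and Lieb \cite{HL},
\[
K(x,y)=G_h(x,y)-G_h(x)G_h(y).
\]
To see it, take a pair counted by $Z_h(x,y)Z_h(\emptyset)$ and exchange the matchings along the path starting at $y$, unless that path ends at $x$. This is a bijection onto the pairs counted by $Z_h(x)Z_h(y)$.

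Under $\mu_{L,h}^{\otimes2}$, the number $h^2K(x,y)$ is the probability that $x$ and $y$ are monomers of the first matching and are joined by a path. Hence $h^2\sum_yK(x,y)\leq hG_h(x)\leq h$. With Lemma \ref{lem:RP}(b), this gives
\begin{equation}\label{eq:K}
\sum_{y\in Y}K(x,y)\leq\frac{2|Y|}{hN}+C|Y|^{1-\alpha}
\end{equation}
for every set $Y$ of parity opposite to $x$.

Suppose that $x\leftrightarrow z$ and that $x,z$ are at distance at least four. Their component contains a path $\beta$ whose first and last edges are in $M'$ and whose ends $x',z'$ are within distance one of $x,z$. A given $\beta$ occurs with weight at most $G_h(\beta)G_{h'}(A,\beta^\circ)$, where $\beta^\circ$ is $\beta$ without its ends. By (a) and the Cauchy--Schwarz inequality, the sum over $\beta$ from $x'$ to $z'$ is at most $2dK(x',z')^{1/2}$. Let $\omega_h(z-x)$ be the sum of these bounds over $x',z'$, and put $\omega_h=1$ at distances below four. Then \eqref{eq:omega} follows from \eqref{eq:K}.
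\end{proof}

\paragraph{Uniqueness of the local limit.}
Write $M'(x)$ for the partner of $x$ in a matching $M'$. An \emph{$M'$-path} is a sequence $(x_j)$ of distinct even vertices, covered by $M'$, such that $x_{j+1}$ is adjacent to $M'(x_j)$. We identify it with the self-avoiding path $\dots,x_j,M'(x_j),x_{j+1},\dots$. If it is finite, it begins and ends with a dimer of $M'$. Given a second matching $M$, the orbits of the map $\pi=M\circ M'$ on even vertices are $M'$-paths.

Let $\xi=(\xi_t)$ be a field of signs on the even vertices. A \emph{score} of range $\rho$ assigns a number $\varphi_j$ to the $j$th vertex of an $M'$-path, by a fixed bounded rule which is invariant under even translations. The rule may use only $x_{j-\rho},\dots,x_{j+\rho}$ and the restrictions of $M'$ and $\xi$ to $x_j+B_{3\rho}$. In particular it does not use $M$. Define $\Phi_0=0$ and $\Phi_{j+1}=\Phi_j+\varphi_j$.

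We call $x$ an \emph{$(R,n)$-wall} of $(M,M')$ if there is an $M'$-path $(x_j)_{|j|\leq n}$ with $x_0=x$, all of whose vertices are covered by $M$, such that
\[
x_{j+1}=\pi(x_j)\quad\text{unless }0\leq j<R,\qquad\text{and}\qquad\Phi_j\leq R-|j|/R\quad\text{for }|j|\leq n-\rho .
\]

\begin{lemma}\label{lem:walls}
Fix a score, an integer $R\geq1$ and $\delta>0$. There are $n$ and $c_1>0$ such that the following holds for large $L$, all $\xi$ and all $A,A'\subset V_L$. At most $Z^2e^{-c_1N}$ pairs in $\D(A)\times\D(A')$ have $\delta N$ or more $(R,n)$-walls.
\end{lemma}
\begin{proof}
The constants $c,C,\delta'$ below do not depend on $n$, which is taken large. For each pair with at least $\delta N$ walls, fix a witnessing path for each wall. A witness is a union of at most $R+1$ intervals of $\pi$-orbits. If the witness of $x'$ meets that of $x$, then one of $x'_0,\dots,x'_R$ is within $n$ steps of $\pi^{\pm1}$ from the witness of $x$. So each witness meets at most $Cn$ others.

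Put $k=\lfloor\delta'N/n\rfloor$ with $\delta'$ small. Choose a set of $k$ walls with disjoint witnesses, and truncate each witness to an index range $[-n_1,n_2]$ with $n_1,n_2\in(n/2,n]$. For each pair, the number of such choices is at least
\begin{equation}\label{eq:lower}
\frac1{k!}\Big(\frac{\delta N}2\Big)^k\Big(\frac n2\Big)^{2k}\geq(cn^3)^k .
\end{equation}

We now bound from above the total number of pairs together with such choices. Let $\Gamma$ be the family of truncated paths and $U$ its set of endpoints. Given $\Gamma$, there are at most $Z(A',\Gamma)$ possibilities for $M'$. Given $\Gamma$ and $M'$, we know the score along each path, which is read from its even end. A maximiser $j$ of the partial sums satisfies $\Phi_j\geq0$, and hence $|j|\leq R^2$. \emph{So the positions of the $k$ walls are determined up to $C^k$ possibilities.}

Given the walls, the $M$-partner of every vertex of $\Gamma$ is known, except at the endpoints and at $2R$ vertices next to each wall. There are at most $C^k$ choices for these partners. If $S$ is the set of those partners which lie outside $\Gamma$, the rest of $M$ belongs to $\D(A\cup S\cup\Gamma)$. The set $S$ consists of neighbours of $U$ and of vertices within distance $2R+1$ of the $k$ walls. It therefore lies in a family $\mathcal S(U)$, depending only on $U$, of at most $C^k\binom Nk$ sets. The total is at most
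\begin{align*}
C^k\sum_{|U|=2k}\sum_\Gamma Z(A',\Gamma)\max_{S\in\mathcal S(U)}Z(A,S,\Gamma)
&\leq C^k\sum_{|U|=2k}\Big(\sum_\Gamma Z(A',\Gamma)^2\Big)^{1/2}\Big(\sum_{S\in\mathcal S(U)}\sum_\Gamma Z(A,S,\Gamma)^2\Big)^{1/2}\\
&\leq C^k\binom N{2k}\binom Nk^{1/2}Z^2\ \leq\ (Cn^{5/2})^kZ^2,
\end{align*}
by Lemma \ref{lem:paths}(a). Dividing by \eqref{eq:lower}, we find at most $(Cn^{-1/2})^kZ^2$ pairs. This proves the lemma for large $n$.
\end{proof}

For each fixed $h>0$ the monomer-dimer model on $\Z^d$ has a unique Gibbs measure \cite{HL,vdB}, so $\mu_{L,h}$ converges locally as $L\to\infty$. By compactness and a diagonal argument, we may fix numbers $h_L\in(0,1]$ with $h_L\to0$ and $h_LN\to\infty$ such that $\mu_{L,h_L}$ converges locally, along all even $L$, to a measure $\mu$. A vertex is uncovered with probability $h_LG_{h_L}(o)\leq h_L$, so $\mu$ is supported on dimer covers. We write $f_t$ for the translate by $t$ of a local function $f$.

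\begin{proposition}\label{prop:local}
For every local function $f$ and every $n_0$,
\[
\lim_{L\to\infty}\ \sup_{|A|\leq n_0}\ \Av_t\Big|\frac1Z\sum_{M\in\D(A)}\big(f_t(M)-\mu(f)\big)\Big|=0 .
\]
\end{proposition}
\begin{proof}
By linearity, let $f$ be the indicator that an edge set contains some given edges in a box $\Lambda$. Suppose the claim fails. Then, along a subsequence, there are sets $A$ with $G(A)\geq\eta>0$ and deterministic signs $\xi_t$ such that
\[
\Av_t\,\xi_t\,\mathbb E[f_t(M)-f_t(M')]\geq\eta .
\]
Here $M$ is uniform on $\D(A)$ and $M'\sim\mu_{L,h_L}$ is independent of it. Pass to a further subsequence along which $(M,M',\xi)$, seen from a uniform even vertex, converges locally to a law $\nu$. This law is invariant under even translations, and
\begin{equation}\label{eq:contra}
\nu[\xi_of(M)]-\nu[\xi_of(M')]\geq\eta .
\end{equation}
Under $\nu$ both matchings are dimer covers. The components of their union are finite loops and bi-infinite paths; we call the latter \emph{strands}. Exchanging $M$ and $M'$ along a finite loop preserves $\nu$, because it preserves the law on the torus. If $\beta_o$ is the component of $o$, Lemma \ref{lem:paths}(b) and Fatou's lemma give
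\begin{equation}\label{eq:thin}
r^{-d}\,\nu\big[|\beta_o\cap B_r|\big]\longrightarrow0\qquad(r\to\infty).
\end{equation}
Let $\nu_p$ be obtained from $\nu$ by exchanging $M$ and $M'$ on each strand independently with probability $p$. Doing the same on the finite loops would not change this law. Fix $0<p<1$.

\emph{Step 1: there are no walls under $\nu_p$.} On the torus, delete each dimer of $M$ independently with probability $\varepsilon$. Then exchange the matchings on each component independently with probability $p$. For fixed $\varepsilon$ the component sizes have exponential tails, so this operation commutes with the local limit. As $\varepsilon\to0$, the limit converges to $\nu_p$. Hence, for $\varepsilon=\varepsilon_L\to0$ slowly enough, the resulting random pair converges locally to $\nu_p$. With probability tending to one it has $o(N)$ monomers.

Each value of the original pair has probability at most $\eta^{-1}Z^{-2}$. After the deletion, a value with $j$ monomers in total has probability at most $\eta^{-1}(2d+1)^jZ^{-2}$. The exchange averages over bijections which preserve $j$, so it preserves this bound. There are $e^{o(N)}$ ways to choose $o(N)$ monomers. Thus, for any score, $R$ and $\delta$, Lemma \ref{lem:walls} gives an $n$ for which the expected number of $(R,n)$-walls is at most $(\delta+o(1))N$. Being an $(R,n)$-wall is a local event, and $\delta$ is arbitrary. So for every score and every $R$,
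\begin{equation}\label{eq:nowall}
\nu_p\big(o\text{ is an $(R,n)$-wall for all large }n\big)=0 .
\end{equation}

\emph{Step 2: all strands have the same averages.} The map $\pi$ is a translation-covariant bijection of the even vertices. Moving the origin to $\pi(o)$ therefore preserves $\nu_p$. By Birkhoff's theorem, every score has an average along each strand, and the forward and backward averages agree. We claim that this average is almost surely the same for all strands.

Otherwise, after we subtract a constant from the score, there is positive probability that one strand has positive average and another has negative average. Consider the steps $x\to y$, where $y$ is any neighbour of $M'(x)$. Every even vertex has $2d$ outgoing and $2d$ incoming steps. Let $\mathcal R$ be the set of even vertices reachable from the strands of positive average. No step leaves $\mathcal R$. By translation invariance the steps leaving and entering $\mathcal R$ have equal density, so almost surely no step enters it. Two even vertices with a common neighbour $a$ both receive a step from $M'(a)$. Hence $\mathcal R$ is empty or contains every even vertex.

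So, with positive probability, steps lead from a strand of positive average to a strand of negative average. Take a shortest sequence of steps from the first strand to the second. Attach to it the past of its first vertex $x_0$ and the future of its last vertex. This gives a bi-infinite $M'$-path with $\limsup_{|j|\to\infty}\Phi_j/|j|<0$. For some $R$, the vertex $x_0$ is then an $(R,n)$-wall for all large $n$. This contradicts \eqref{eq:nowall}.

\emph{Step 3: an exchange has zero average effect.} For an even vertex $x$ on a strand $\beta$, define
\[
\Delta(x)=\sum_{t:\ x\in t+\Lambda}\frac{\xi_t\,\big(f_t(M'\triangle\beta)-f_t(M')\big)}{\#\{\text{even vertices of $\beta$ in }t+\Lambda\}},
\]
and put $\Delta=0$ off the strands. Let $D(x)$ be the average of $\Delta$ along the $\pi$-orbit of $x$. Replacing $\beta$ by its portion within $\rho$ steps of $x$ gives scores, which converge boundedly to $\Delta$ on the strands as $\rho\to\infty$. By Step 2, $D$ takes a common value $D_*$ on all strands.

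Translation-invariant events are invariant under the shift to $\pi(o)$. So $\Delta(o)-D(o)$ has conditional mean zero given these events. The spatial ergodic theorem then shows that, if strands exist, they have positive density and
\[
D_*=\lim_{r\to\infty}\frac{\sum_{x\in B_r\text{ even}}\Delta(x)}{\#\{x\in B_r:\ x\text{ is even and lies on a strand}\}} .
\]
On the event that $\beta_o$ is a strand, exchange $M$ and $M'$ along it. Since $0<p<1$, the new configuration has a law absolutely continuous with respect to $\nu_p$. The function $\Delta$ changes only within a bounded distance of $\beta_o$, so \eqref{eq:thin} shows that $D_*$ is unchanged. On $\beta_o$, however, $\Delta$ changes sign and $\pi$ is reversed, so $D(o)$ changes sign. Hence $D(o)=0$ almost surely.

\emph{Step 4: conclusion.} Only boundedly many strands meet $\Lambda$, so $\psi(p)=\nu_p[\xi_of(M')]$ is a polynomial. For $0<p<1$,
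\[
(1-p)\psi'(p)=\mathbb E\sum_{\substack{\beta\text{ a strand,}\\ \text{not exchanged}}}\xi_o\big(f(M'\triangle\beta)-f(M')\big)=\mathbb E\big[\Delta(o);\ \beta_o\text{ not exchanged}\big].
\]
The second equality follows from translation invariance. The last event is invariant under the shift to $\pi(o)$, so we may replace $\Delta(o)$ by $D(o)=0$. Thus $\psi(0)=\psi(1)$, which contradicts \eqref{eq:contra}.
\end{proof}

\paragraph{Removing monomers.}
We next express monomer correlations through local functions. For a matching $M$, let $\zeta_r(M)$ be the set of vertices of $B_{4r}$ which are not matched to a vertex outside $B_{4r}$. Define the flux
\[
F_i(x)=(-1)^{x_1+\dots+x_d}\Big(\one_M(\{x,x+\boldsymbol e_i\})-\frac1{2d}\Big).
\]
For even $b$, let $F_i^b(x)$ be its average over $x+[0,b)^d$, and put
\[
\Theta(M)=\Av_{x\in B_{2r}}\sum_i|F_i^b(x)|.
\]
The following deterministic lemma is proved in the appendix.

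\begin{lemma}\label{lem:Hall}
There is $c_*>0$, depending only on $d$, with the following property. Let $q(S)=0$, and let $r$ be large in terms of $S$ and $b$. Suppose that the vertices of $B_{4r}$ not covered by $M$ are exactly those of $S$, and that $\zeta_r(M)$ has no dimer cover. Then $\Theta(M)\geq c_*$.
\end{lemma}

\begin{proposition}\label{prop:neutral}
If $q(S)=0$, the limit $g(S)=\lim_LG(S)$ exists, and for every $n_0$,
\[
\lim_{L\to\infty}\ \sup_{|A|\leq n_0}\ \Av_t\big|G(A,S+t)-g(S)G(A)\big|=0 .
\]
\end{proposition}
\begin{proof}
For fixed $r$ we may discard the boundedly many $t$ for which $t+B_{5r}$ meets $A$. Let $f^r(M)$ be the number of dimer covers of $\zeta_r(M)\setminus S$ divided by the number of dimer covers of $\zeta_r(M)$, or zero if the latter vanishes. This is a local function. Grouping configurations according to their dimers not contained in $t+B_{4r}$, we get
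\[
G(A,S+t)=\frac1Z\sum_{M\in\D(A)}f^r_t(M)+w_r(A,t).
\]
Here $Zw_r(A,t)$ counts the $M\in\D(A\cup(S+t))$ for which the set $\zeta_r$, formed around $t$, has no dimer cover. It suffices to prove that
\begin{equation}\label{eq:w}
\lim_{r\to\infty}\limsup_{L\to\infty}\sup_{|A|\leq n_0}\Av_tw_r(A,t)=0 .
\end{equation}
Indeed, Proposition \ref{prop:local} with $A=\emptyset$ then shows that $G(S)$ and $\mu(f^r)$ have a common limit $g(S)$, and the same proposition with general $A$ gives the claim.

We first note that
\begin{equation}\label{eq:flux}
\epsilon_b:=\sum_i\mu\big(|F_i^b(o)|\big)\longrightarrow0\qquad(b\to\infty).
\end{equation}
Under $\mu_{L,h}$ the variable $F_i^b(o)$ has mean zero. The covariance of two edge indicators is $\frac12\mathbb E[\tilde s(e)\tilde s(e')]$ for two independent samples. Exchanging the samples on the component of $e$ bounds its absolute value by the probability that $e$ and $e'$ are in the same component. So \eqref{eq:flux} follows from Lemma \ref{lem:paths}(b) with $h'=h=h_L$.

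Now fix $H>0$ and put $h=H/N$. Give each $M\in\D(A\cup(S+t))$ weight $1/Z$, and sample $M'\sim\mu_{L,h}$ independently. The components of $M\cup M'$ which meet $S+t$ are paths, possibly of length zero; call them \emph{arms}. If no arm meets $A$, exchange the matchings on all arms, and call the result $(\hat M,\hat M')$. Then $\hat M\in\D(A\cup Y)$, where $Y$ is the set of monomers of $M'$ on the arms, and $|Y|\leq|S|$. The matching $\hat M'$ avoids $S+t$, and its other monomers are those of $M'$ outside $Y$. This map is injective. Summing over $\hat M'$ and using $G_h(S)\leq1$, we see that each value of $\hat M$ has weight at most $h^{|Y|}/Z$.

The difference $|\Theta_t(M)-\Theta_t(\hat M)|$ is at most $Cr^{-d}$ times the number of vertices of the arms in $t+B_{4r}$. Lemmas \ref{lem:Hall} and \ref{lem:paths}(b) therefore give
\[
c_*w_r(A,t)\leq C\sum_{x\in S+t}\Big(\sum_{z\in A}\omega_h(z-x)+r^{-d}\sum_{z\in t+B_{4r}}\omega_h(z-x)\Big)+\sum_{|Y|\leq|S|}\frac{h^{|Y|}}Z\sum_{\hat M\in\D(A\cup Y)}\Theta_t(\hat M).
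\]
Average over $t$, and use \eqref{eq:omega}, Proposition \ref{prop:local} and $\sum_Yh^{|Y|}\leq e^H$. We obtain
\[
c_*\limsup_{L\to\infty}\sup_{|A|\leq n_0}\Av_tw_r(A,t)\leq C\big(H^{-1/2}+r^{-d\alpha/2}\big)+e^H\epsilon_b,
\]
where $C$ depends only on $d$, $|S|$ and $n_0$. Letting $r$, then $b$, then $H$ tend to infinity proves \eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Local convergence is Proposition \ref{prop:local} with $A=\emptyset$. Let $\bar\phi_+$ and $\bar\phi_-$ be the averages of $\phi_x$ over $V_L^e$ and $V_L^o$. For polynomials depending on $t$, write $X_t\approx X'_t$ if, for every $n_0$,
\[
\sup_{|A|\leq n_0}\Av_t\big|\langle\phi_A(X_t-X'_t)\rangle\big|\longrightarrow0 .
\]
This relation is preserved by multiplication by $\bar\phi_\pm$. Proposition \ref{prop:neutral} says that $\phi_{S+t}\approx g(S)$ when $q(S)=0$.

Let $q=q(S)>0$. In $\langle\phi_A\phi_{S+t}\bar\phi_-^{\,q}\rangle$, replace each factor $\bar\phi_-$ by the average of $\phi_y$ over the odd $y\in t+B_R$. By Lemma \ref{lem:RP}(b) the error is at most $CqR^{-d\alpha}$, uniformly in $A$ and $t$. The product which now multiplies $\phi_A$ is a fixed combination of translates by $t$ of monomials of charge zero. By Proposition \ref{prop:neutral} it is $\approx c_R$ for a constant $c_R$. Taking $A=\emptyset$ shows that $c_R$ converges as $R\to\infty$. Hence
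\[
\phi_{S+t}\,\bar\phi_-^{\,q}\approx c(S),\qquad\text{where } c(S)=\lim_L\langle\phi_S\bar\phi_-^{\,q}\rangle .
\]
For $S=\{o\}$ this shows that $\gamma=\lim_L\gamma_L$ exists. It is positive by Theorem \ref{thm:T}. Averaging over $t$ gives $\bar\phi_+\bar\phi_-\approx\gamma$. This last relation does not involve $t$ and is uniform in $A$, so it may be multiplied by $\phi_{S+t}$. For general $S$ with $q>0$ we get
\[
\gamma^q\phi_{S+t}\approx\phi_{S+t}\,\bar\phi_-^{\,q}\,\bar\phi_+^{\,q}\approx c(S)\,\bar\phi_+^{\,q}.
\]
Put $g(S)=c(S)\gamma^{-q/2}$, and argue symmetrically when $q<0$. The function $g$ inherits the symmetries of the lattice, and in all cases
\[
\phi_{S+t}\approx g(S)\big(\bar\phi_\pm/\sqrt\gamma\big)^{|q(S)|},
\]
with the sign of $q(S)$. Apply this to $S_1,\dots,S_n$ in turn. It shows that, in $L^1$ over $t_1,\dots,t_n$,
\[
G(S_1+t_1,\dots,S_n+t_n)=\prod_ig(S_i)\cdot\gamma^{-(q_++q_-)/2}\big\langle\bar\phi_+^{\,q_+}\bar\phi_-^{\,q_-}\big\rangle+o(1),
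\]
where $q_+$ and $-q_-$ are the sums of the positive and of the negative charges. The bracket vanishes unless $q_+=q_-$, and in that case it tends to $\gamma^{q_+}$. This proves \eqref{eq:fact}.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:RP}]
We use the chessboard argument of \cite{FSS,FILS}. Related spin representations of dimers appear in \cite{SS,TW}. Let $\int$ extract the coefficient of $\phi_{V_L}$. For labels $(v_x,n_x)\in\mathbb C\times\{0,1\}$, define
\[
\Xi=\int\prod_{\{x,y\}\in E_L}e^{(\phi_x+v_x)(\phi_y+v_y)}\prod_x\phi_x^{n_x}\,e^{(h-2d\bar v_x)\phi_x-d|v_x|^2}.
\]
Put $A=\{x:n_x=1\}$ and $a_x=h+\sum_{y\sim x}v_y-2d\bar v_x$. Expanding the exponentials gives
\[
|\Xi|=e^{-\frac12\sum_{\{x,y\}\in E_L}|v_x-\bar v_y|^2}\,|\mathcal Z(A;a)|,\qquad \mathcal Z(A;a):=\sum_YZ(A,Y)\prod_{y\in Y}a_y .
\]

Cut the torus into two halves along a pair of opposite hyperplanes which bisect edges. Expand the exponentials on the cut edges in power series. This writes $\Xi=\sum_jT_jT'_j$, where $T_j$ and $T_j'$ are the same function of the labels on the two halves, identified by reflection. Conjugating $v$ conjugates this function. The Cauchy--Schwarz inequality gives $|\Xi|^2\leq\Xi^+\Xi^-$, where $\Xi^\pm$ keeps the labels on one half and puts their conjugate mirror image on the other.

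Maximise $|\Xi|$ over labellings with values in a finite set closed under conjugation. Call an edge bad if the labels at its ends are not conjugate, and choose a maximiser with the fewest bad edges. We may assume that the maximum is positive. If there is a bad edge, cut through it. Both reflected labellings are then maximisers, and one of them has fewer bad edges. So there is no bad edge. This means that $n$ is constant and that $v$ takes conjugate constant values on the two sublattices. In that case $a_x=h$ for all $x$, and $|\Xi|$ equals $Z_h(\emptyset)$ or $1$. For all $A$ and $v$ we have thus proved
\begin{equation}\label{eq:GD}
|\mathcal Z(A;a)|\leq Z_h(\emptyset)\exp\Big(\frac12\sum_{\{x,y\}\in E_L}|v_x-\bar v_y|^2\Big).
\end{equation}
Taking $v=0$ gives (a). Taking $h=0$, $A=\emptyset$ and $v_x=\lambda\cos(k\cdot x)$, and expanding to second order in real $\lambda$, gives (c).

For (b), we may assume by symmetry that $V'=V_L^o$. Let $f$ be a real function supported on $V'$ with sum zero. Solve $\sum_{y\sim x}(w_y-w_x)=f(x)$ with $w$ real, and put $\mathcal E=\sum_{\{x,y\}\in E_L}(w_x-w_y)^2$. For complex $\lambda$, take $v=\lambda w$ on even vertices and $v=\bar\lambda w$ on odd vertices. Then $a=h+\lambda f$, and the right side of \eqref{eq:GD} is $Z_h(\emptyset)e^{|\lambda|^2\mathcal E/2}$. Cauchy's estimate for the derivative at $\lambda=0$ gives
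\[
\Big|\sum_yf(y)G_h(A,y)\Big|\leq\sqrt{e\,\mathcal E}.
\]
Let $f$ be the difference of the uniform probability measures on $Y$ and on $V'$. Then $|\hat f|\leq2$ and $N^{-1}\sum_k|\hat f(k)|^2\leq1/|Y|$. Splitting the following sum at $|k|=|Y|^{-1/d}$ and using $d>2$, we get
\[
\mathcal E\leq\frac CN\sum_{k\neq0}\frac{|\hat f(k)|^2}{|k|^2}\leq C|Y|^{-2\alpha}.
\]
Applying this bound separately to the parts of $Y$ on which $G_h(A,y)$ lies above and below its mean gives (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Hall}]
The constants $c,C$ depend only on $d$. Write $\zeta=\zeta_r(M)$, and let $\mathcal N(X)$ be the set of neighbours of $X$ in $\zeta$. The set $\zeta$ contains $B_{4r-1}$ and has charge zero. By Hall's theorem there is a set $X\subset\zeta$ of even vertices with $|\mathcal N(X)|<|X|$. Take it minimal under inclusion. The odd vertices of $\zeta\setminus\mathcal N(X)$ also violate Hall's condition; let $X'$ be a minimal violating subset of them. The sets $\mathcal R=X\cup\mathcal N(X)$ and $\mathcal R'=X'\cup\mathcal N(X')$ are disjoint, and by minimality each is connected.

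Since $M$ matches $X\setminus S$ into $\mathcal N(X)$, the set $X$ meets $S$, and fewer than $|S|$ vertices of $\mathcal N(X)$ are not matched into $X$. For a set $Y\subset B_{4r-2}$ of even vertices, the number of edges of $\Z^d$ leaving $Y\cup\mathcal N(Y)$ is $2d(|\mathcal N(Y)|-|Y|)$. The isoperimetric inequality therefore gives
\[
|\mathcal N(Y)|\geq|Y|+c|Y|^{1-1/d}.
\]
In particular $X\not\subset B_{4r-2}$. Put $a_j=|X\cap B_j|$. For $j\leq r$, connectedness shows that $a_j$ is at least $j/2$ minus a constant depending on $S$. The last display, with $Y=X\cap B_j$, gives
\[
a_{j+2}\geq a_j+ca_j^{1-1/d}-|S| .
\]
Hence $|\mathcal R\cap B_r|\geq cr^d$ for large $r$, and the same holds for $\mathcal R'$. Put $u=\one_{\mathcal R}$ and $\nabla_iu(x)=u(x+\boldsymbol e_i)-u(x)$. The edge-isoperimetric inequality in a box \cite{BL} yields
\begin{equation}\label{eq:iso}
\sum_{x\in B_r}\sum_i|\nabla_iu(x)|\geq cr^{d-1}.
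\end{equation}

Within $B_{4r-1}$, every edge leaving $\mathcal R$ has its odd end in $\mathcal R$, and all but $|S|$ of these edges are vacant. On the vacant ones, $F_i\nabla_iu=-|\nabla_iu|/(2d)$. The flux $F$ is divergence-free in $B_{4r}\setminus S$. For $0\leq\chi\leq1$ supported in $B_{3r}$, summation by parts shows that $|\sum_{x,i}F_i\nabla_i(u\chi)|\leq|S|$. By the product rule,
\begin{equation}\label{eq:parts}
\sum_{x,i}\chi(x+\boldsymbol e_i)\,|\nabla_iu(x)|\leq C|S|+2d\,\Big|\sum_{x,i}F_i(x)\,u(x)\,\nabla_i\chi(x)\Big| .
\end{equation}
We use cutoffs whose first and second differences are $O(r^{-1})$ and $O(r^{-2})$. Taking $\chi=1$ on $B_{2r+1}$ gives $\sum_{x\in B_{2r}}\sum_i|\nabla_iu(x)|\leq Cr^{d-1}$.

Next take $\chi=1$ on $B_{r+1}$, with support in $B_{3r/2}$. By the bound just proved, the gradient of $u\nabla_i\chi$ has $\ell^1$ norm at most $Cr^{d-2}$. Replacing $F_i$ by $F_i^b$ in \eqref{eq:parts} therefore causes an error of at most $Cbr^{d-2}$. Together with \eqref{eq:iso}, this gives
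\[
cr^{d-1}\leq C|S|+Cbr^{d-2}+Cr^{d-1}\Theta(M),
\]
which proves the lemma for large $r$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BenassiU} C. Benassi and D. Ueltschi. Loop correlations in random wire models. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{vdB} J. van den Berg. On the absence of phase transition in the monomer-dimer model. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
\bibitem{BetzU} V. Betz and D. Ueltschi. Spatial random permutations and Poisson--Dirichlet law of cycle lengths. \emph{Electron. J. Probab.} 16 (2011).
\bibitem{BKLM} J. E. Bj\"ornberg, M. Kotowski, B. Lees and P. Mi{\l}o\'s. The interchange process with reversals on the complete graph. \emph{Electron. J. Probab.} 24 (2019).
\bibitem{BL} B. Bollob\'as and I. Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11 (1991).
\bibitem{CSW} N. Chandgotia, S. Sheffield and C. Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468.
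\bibitem{EP} D. Elboim and R. Peled. Limit distributions for Euclidean random permutations. \emph{Comm. Math. Phys.} 369 (2019).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity I. \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{GUW} C. Goldschmidt, D. Ueltschi and P. Windridge. Quantum Heisenberg models and their probabilistic representations. \emph{Contemp. Math.} 552 (2011).
\bibitem{GLU} S. Grosskinsky, A. A. Lovisolo and D. Ueltschi. Lattice permutations and Poisson--Dirichlet distribution of cycle lengths. \emph{J. Stat. Phys.} 146 (2012).
\bibitem{HH} A. Hammond and T. Helmuth. Directed spatial permutations on asymmetric tori. arXiv:2306.03064.
\bibitem{HL} O. J. Heilmann and E. H. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25 (1972).
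\bibitem{KRS} C. Kenyon, D. Randall and A. Sinclair. Approximating the number of monomer-dimer coverings of a lattice. \emph{J. Stat. Phys.} 83 (1996).
\bibitem{KTW} A. Klippel, L. Taggi and W. Wu. Dimer model and random lattice permutations with general weights. arXiv:2609.29671.
\bibitem{LS} R. Lyons and O. Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27 (1999).
\bibitem{Nahum} A. Nahum, J. T. Chalker, P. Serna, M. Ortu\~no and A. M. Somoza. Length distributions in loop soups. \emph{Phys. Rev. Lett.} 111 (2013).
\bibitem{OAI} OpenAI. The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet. Preprint, October 2026, github.com/openai/math.
\bibitem{QT} A. Quitmann and L. Taggi. Macroscopic loops in the $3d$ double-dimer model. arXiv:2206.08284.
\bibitem{SS} M. Salmhofer and E. Seiler. Proof of chiral symmetry breaking in strongly coupled lattice gauge theory. \emph{Comm. Math. Phys.} 139 (1991); erratum, 146 (1992).
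\bibitem{Schramm} O. Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147 (2005).
\bibitem{Sheffield} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).
\bibitem{T} L. Taggi. Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\Z^d$, $d\geq3$. \emph{Comm. Pure Appl. Math.} 75 (2022). Corrected version: arXiv:1909.06558.
\bibitem{TW} L. Taggi and W. Wu. Mermin--Wagner theorem for dimers, monomer double-dimers, and spatial random permutations. arXiv:2312.16911.
\bibitem{U} D. Ueltschi. Universal behaviour of 3D loop soup models. arXiv:1703.09503.
\end{thebibliography}

\end{document}
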